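\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,enumerate}

\def\Def{\textbf}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\cK{{\mathcal K}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cZ{{\mathcal Z}}
\def\va{{\mathbf a}}
\def\vb{{\mathbf b}}
\def\ve{{\mathbf e}}
\def\vv{{\mathbf v}}
\def\vx{{\mathbf x}}
\def\vy{{\mathbf y}}
\def\vz{{\mathbf z}}
\def\conv{\operatorname{conv}}
\def\codim{\operatorname{codim}}
\def\ord{\operatorname{ord}}
\def\reg{\operatorname{reg}}
\def\Proj{\operatorname{Proj}}
\def\Spec{\operatorname{Spec}}
\def\Sym{\operatorname{Sym}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
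\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Very ample polytopes and the degrees of their gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The gaps of a very ample lattice polytope can have arbitrarily large degree, even when the dimension and the number of lattice points are fixed. We show that a very ample $d$-polytope of normalized volume $V$ with $N\ge 2d+2$ lattice points has no gap of degree greater than $V-2N+2d+2$. This bound is attained for all $d\ge3$ and all such $N$. Only finitely many very ample $d$-polytopes have fewer lattice points.

We also prove the Eisenbud--Goto regularity bound for normal projective toric varieties whose codimension exceeds their dimension, and for smooth toric varieties embedded by complete linear systems. For all normal projective toric varieties, the regularity is at most twice the degree.
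\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

A lattice polytope $\cP$ is \emph{very ample} if, for all large $k$, every lattice point of $k\cP$ is a sum of $k$ lattice points of $\cP$. The finitely many exceptions are its \emph{gaps}, and the largest $k$ for which there is one is denoted by $\gamma(\cP)$. This number is the main ingredient of the Castelnuovo--Mumford regularity of the toric variety of $\cP$. Section \ref{Background} contains the definitions and an account of earlier work.

Beck, Delgado, Gubeladze, and Micha{\l}ek \cite[Theorem 3.3]{BDGM} showed that $\gamma$ is unbounded on very ample $3$-polytopes with eight lattice points. Their polytopes $\cP_m$ have normalized volume $m+6$ and $\gamma(\cP_m)=m-2$. How large $\gamma$ can be for a given volume has remained open. The Eisenbud--Goto conjecture predicts $\gamma(\cP)\le V-N+d$, where $d$ is the dimension, $V$ the normalized volume, and $N$ the number of lattice points. The known general bounds exceed $V$ by a factor that grows with $N$.

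In this paper we prove that a very ample polytope with gaps satisfies
\[
\gamma(\cP)\le V-2N+2d+2\qquad\text{if } N\ge2d+2\ \text{ or }\ d=3
\]
(Theorem \ref{main}). Thus the polytopes $\cP_m$ are extremal, and so are suitable segmental fibrations for all $d\ge3$ and $N\ge 2d+2$ (Example \ref{sharp}). The threshold $2d+2$ is exactly where $\gamma$ becomes unbounded: below it there are only finitely many very ample $d$-polytopes (Theorem \ref{finite}).

The argument applies to all very ample point configurations. It gives the Eisenbud--Goto inequality for normal toric varieties of codimension greater than their dimension, for all smooth polytopes, and for all very ample polytopes of dimension at most four (Corollary \ref{EG}). We do not prove the inequality for every normal toric variety. In the remaining cases, which are finite in number for each $d$, our bound has an additive error of at most $(d^2-1)/2$, and the regularity is at most twice the degree.

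The proof has two parts. In Section \ref{Modules} we bound the top degree of any graded module of finite length by a sum of contributions, one for each degree. In Section \ref{Gaps} we compare these contributions, for the module spanned by the gaps, with the entries of the $h^*$-vector, whose sum is $V$.

\section{Gaps, volume, and regularity}\label{Background}

In this section we fix notation, review the known bounds, and prove a growth estimate for Hilbert functions (Lemma \ref{growth}) that is used throughout.

\subsection{Very ample configurations}

Let $d\ge1$ and let $\cA\subset\ZZ^d$ be a finite set that affinely generates $\ZZ^d$. We identify $\cA$ with $\cA\times\{1\}\subset\ZZ^{d+1}$ and call the last coordinate the \Def{degree}. Put
\[
C=\RR_{\ge0}\cA,\qquad M=\ZZ_{\ge0}\cA,\qquad \overline M=C\cap\ZZ^{d+1}.
\]
The elements of $\overline M\setminus M$ are the \Def{gaps}, and $\cA$ is \Def{very ample} if there are finitely many. Equivalently, the toric variety $X_\cA=\Proj\CC[M]$ is normal \cite[Proposition 2.1]{BDGM}. If there are gaps, we write $\alpha(\cA)$ and $\gamma(\cA)$ for their smallest and largest degree. We call $\cA$ \Def{polytopal} if it is the set of all lattice points of $\cP=\conv(\cA)$. In that case we also attach these notions to $\cP$, and $\alpha(\cP)\ge2$.

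Let $N=\#\cA$, let $c=N-d-1$, and let $V$ be the normalized volume of $\conv(\cA)$. Then $X_\cA\subset\PP^{N-1}$ has dimension $d$, codimension $c$, and degree $V$. If $c=0$ there are no gaps. The \Def{$h^*$-vector} is defined by
\[
\sum_{\vx\in\overline M}z^{\deg\vx}=\frac{h^*_0+h^*_1z+\dots+h^*_sz^s}{(1-z)^{d+1}},\qquad h^*_s\ne0 .
\]
Here $s\le d$, $h_0^*=1$, $h_1^*\ge c$, and $\sum_jh^*_j=V$. We use three standard facts.
\begin{enumerate}[(F1)]
\item The algebra of a normal affine monoid is Cohen--Macaulay \cite{Hochster}.
\item If $\cQ\subset\cP$ are lattice polytopes, then $h^*_j(\cQ)\le h_j^*(\cP)$ for all $j$ \cite{StanleyMono}.
\item If $\cQ$ is a lattice $d$-polytope and $j\ge d\ge2$, then every lattice point of $j\cQ$ is the sum of a lattice point of $\cQ$ and one of $(j-1)\cQ$ \cite[Section 1.3]{BGT}. In particular, polytopes with gaps have $d\ge3$.
\end{enumerate}

If $\vx$ is a gap, $\va\in\cA$, and $\vx-\va\in C$, then $\vx-\va$ is a gap too.

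\begin{definition}
A gap $\vx$ is \Def{minimal} if $\vx-\va\notin C$ for all $\va\in\cA$. For $\vv\in\cA$, it is \Def{$\vv$-rigid} if $\vv$ is the one and only $\va\in\cA$ with $\vx-\va\in C$. We denote the number of minimal gaps of degree $j$ by $f_j$.
\end{definition}

For $\vv\in\cA$ put $\cA_\vv=\cA\setminus\{\vv\}$ and $C_\vv=\RR_{\ge0}\cA_\vv$.

\begin{lemma}\label{delete}
Let $\cA$ be very ample, $\vv\in\cA$, and $\vx$ a gap.
\begin{enumerate}[{\rm (a)}]
\item For some integer $t\ge1$, the point $\vx+t\vv$ is a sum of elements of $\cA_\vv$.
\item $\vx\in C_\vv$.
\item If $\vx$ is $\vv$-rigid, then $\cA_\vv$ spans $\RR^{d+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take the least $t$ with $\vx+t\vv\in M$. For (b), write $\vx=\vy+\lambda\vv$ with $\vy\in C_\vv$ and $\lambda\ge0$. Then $(t+\lambda)\vx=t\vy+\lambda(\vx+t\vv)\in C_\vv$. For (c), apply (b) to the gaps $\vx$ and $\vx-\vv$.
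\end{proof}

\subsection{Regularity}

Let $\cA$ be very ample. By (F1), the only local cohomology modules of $\CC[M]$ are $\CC[\overline M]/\CC[M]$ and the top one, which it shares with $\CC[\overline M]$. Hence the regularity of the ideal sheaf of $X_\cA$ is
\begin{equation}\label{regformula}
\reg X_\cA=\max\big(\gamma(\cA)+2,\ s+1\big),
\end{equation}
where the first entry is omitted if there are no gaps. This formula holds over every field, so nothing is lost by working over $\CC$.

Eisenbud and Goto \cite{EG} conjectured that $\reg X\le\deg X-\codim X+1$ for every nondegenerate projective variety. This is false in general \cite{MP} and open for toric varieties. Since $s\le V-c$ \cite{HKN}, for $X_\cA$ it amounts to
\begin{equation}\label{EGgaps}
\gamma(\cA)\le V-c-1 .
\end{equation}
The conjecture is known, among other cases, for curves \cite{GLP}, for toric varieties of codimension two \cite{PS}, for smooth simplicial toric varieties \cite{HH}, and for simplicial toric varieties of dimension at least three with one singular point \cite{GGG}.

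For arbitrary toric varieties one has Sturmfels' bound $\reg X_\cA\le NcV$ \cite[Theorem 4.5]{Sturmfels}, which can be halved \cite{PS}, and the recent bound $V^V(V-1)$ of Caviglia and Hilmer \cite{CH}. For smooth varieties there is Mumford's bound $(d+1)(V-2)+2$ \cite{BM}. Closest to our subject is the work of Tran \cite{Tran}, who formulated \eqref{EGgaps} for very ample polytopes and bounded $\gamma$ in terms of the number of vertices and the lengths of certain decompositions. Further examples of very ample polytopes with gaps were constructed in \cite{Higashitani,LM}.

\subsection{Points in general position}

The next lemma goes back to Castelnuovo. In this form it is familiar from coding theory \cite{Ran}. Its use for $h$-vectors follows \cite{StanleyDomain,HKN2}.

\begin{lemma}\label{product}
Let $\Gamma\subset\PP^e$ be a finite set in linearly general position, and let $W\subset\CC^\Gamma$ be the space of linear forms, evaluated at fixed representatives of the points. If a subspace $K\subset\CC^\Gamma$ contains a function without zeros, then
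\[
\dim WK\ge\min(\#\Gamma,\ \dim K+e).
\]
\end{lemma}

\begin{proof}
Choose $\Gamma_1\subset\Gamma$ such that $K\to\CC^{\Gamma_1}$ is bijective, and let $\Gamma_2$ consist of $\min(e,\#\Gamma-\#\Gamma_1)$ further points. Suppose that $\lambda\in\CC^\Gamma$ is supported on $\Gamma_1\cup\Gamma_2$ and orthogonal to $WK$. If $k\in K$ has a single nonzero value on $\Gamma_1$, then $\lambda k$ is a linear dependence among at most $e+1$ points, so $\lambda k=0$. Hence $\lambda K=0$ and $\lambda=0$. Thus $WK$ surjects onto $\CC^{\Gamma_1\cup\Gamma_2}$.
\end{proof}

Let $\cB\subset\cA$ span $\RR^{d+1}$, put $c(\cB)=\#\cB-d-1$, and let $g$ be a coset of $\ZZ\cB$ in $\ZZ^{d+1}$. The points of $\RR_{\ge0}\cB\cap g$ span a module $E$ of rank one over $\CC[\ZZ_{\ge0}\cB]$. By (F1) it is Cohen--Macaulay, being a direct summand of the algebra of $\RR_{\ge0}\cB\cap\ZZ^{d+1}$. Write its Hilbert series as $\sum_ih_i(\cB,g)z^i/(1-z)^{d+1}$. Then
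\[
\sum_gh_i(\cB,g)=h_i^*(\conv\cB),\qquad \sum_ih_i(\cB,g)=\deg X_\cB\ge c(\cB)+1 .
\]
Let $f_j(\cB,g)$ be the number of minimal generators of $E$ in degree $j$, so that $0\le f_j(\cB,g)\le h_j(\cB,g)$.

\begin{lemma}\label{growth}
If $\RR_{\ge0}\cB\cap g$ contains a point of degree less than $j$, then
\[
h_j(\cB,g)-f_j(\cB,g)\ge\min\Big(c(\cB),\ \sum_{i\ge j}h_i(\cB,g)\Big).
\]
In particular, the left-hand side is at least $c(\cB)$ if $f_j(\cB,g)>0$, or if $h_i(\cB,g)>0$ for some $i>j$.
\end{lemma}

\begin{proof}
Let $W$ be the space of linear forms on $X_\cB$ and let $\theta_0,\dots,\theta_d\in W$ be general. The forms $\theta_1,\dots,\theta_d$ cut out a reduced set $\Gamma$ of $\deg X_\cB$ points in the dense torus. These points are in linearly general position in $\PP^{c(\cB)}$ \cite[Chapter III, \S1]{ACGH}. Any monomial of $E$ trivializes $E$ on the torus, and $\theta_0,\dots,\theta_d$ is an $E$-regular sequence. So setting $\theta_0=1$ identifies the components of $E/(\theta_1,\dots,\theta_d)E$ with subspaces
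\begin{equation}\label{filtration}
U_0\subset U_1\subset\dots\subset\CC^\Gamma .
\end{equation}
We have $\dim U_i/U_{i-1}=h_i(\cB,g)$ and $\dim U_j/WU_{j-1}=f_j(\cB,g)$. The space $U_{j-1}$ contains the image of a monomial, which has no zeros on $\Gamma$. Now apply Lemma \ref{product} to $K=U_{j-1}$.
\end{proof}

For $\cB=\cA$ and $j\ge1$ we obtain
\begin{equation}\label{hopf}
h_j^*-f_j\ge c\qquad\text{whenever } f_j>0 \text{ or } j<s .
\end{equation}

\section{The top degree of a module of finite length}\label{Modules}

Let $W$ be a complex vector space of dimension $n\ge2$, let $S=\Sym W$, and let $G\ne0$ be a graded $S$-module of finite length.

\begin{definition}\label{sigma}
Let $\Sigma_j\subset\PP(W^*)\times\PP(G_{j-1}^*)$ be the variety of pairs $(p,\xi)$ for which there is a linear form $\eta$ on $WG_{j-1}\subset G_j$ with
\[
\eta(xm)=p(x)\,\xi(m)\qquad\text{for all } x\in W,\ m\in G_{j-1}.
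\]
We put $t_j(G)=\dim\Sigma_j+1$, which is $0$ if $\Sigma_j$ is empty, and $f_j(G)=\dim G_j/WG_{j-1}$.
\end{definition}

\begin{theorem}\label{modulebound}
Let $\gamma$ be the largest degree with $G_\gamma\ne0$. Then there is an $i$ with $f_i(G)>0$ and
\[
\gamma\le i-1+f_i(G)+\sum_{j>i}\big(f_j(G)+t_j(G)\big).
\]
\end{theorem}

If $G$ is generated in degree $i$ and has a linear presentation, then all $t_j$ vanish and we recover the classical bound given by the Buchsbaum--Rim complex. See \cite{CFN} for bounds of that kind, and \cite{KP} for higher normality of projections under a linear presentation hypothesis. The point of Theorem \ref{modulebound} is that generators and relations may have many different degrees. Its proof uses complexes that need not be resolutions, as in \cite{GLP}, and eliminates the generators one degree at a time.

We begin with a version of a standard construction from elimination theory; compare \cite{Jouanolou}. A complex is \Def{exact at a point} if its localization there has no homology in any degree, including $0$.

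\begin{lemma}\label{elimination}
Let $A$ be a polynomial ring over $\CC$ and grade $B=A[y_0,\dots,y_f]$ by the degree in $y$. Let $K$ be a bounded complex of finitely generated graded free $B$-modules such that $K_0=B$ and, for $q\ge1$, the basis elements of $K_q$ have degrees in $[1,q]$. Then there is a complex $K'$ of free $A$-modules with the following properties.
\begin{enumerate}[{\rm (a)}]
\item $K'_0=A$. For $q\ge1$, a basis of $K'_q$ is given by the symbols $b\,y_0^{-\beta_0}\cdots y_f^{-\beta_f}$, where $b$ is a basis element of $K_{q+f}$, all $\beta_i\ge1$, and $\sum\beta_i$ is the degree of $b$.
\item If $K$ is exact at $(z,y)$ for all $y\ne0$, then $K'$ is exact at $z$.
\item The image of $K'_1\to A$, multiplied by any $y_i$, lies in the image of $K_1\to B$.
\end{enumerate}
The construction respects any further gradings of $K$.
\end{lemma}

\begin{proof}
If $f=0$, set $y_0=1$. Otherwise let $\cK$ be the complex of sheaves on $\PP^f_A$ defined by $K$. The only nonzero cohomology groups of its terms are $H^0(\cK_0)=A$ and $K'_q:=H^f(\cK_{q+f})$ for $q\ge1$. The latter have the bases in (a). The hypercohomology spectral sequence supplies maps $K'_{q+1}\to K'_q$ for $q\ge1$ and a single transgression $\operatorname{coker}(K'_2\to K'_1)\to A$. The homology of the resulting complex $K'$ is the hypercohomology of $\cK$. As $\PP^f_A\to\Spec A$ is proper, (b) follows.

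The image of $K_1'$ is the kernel of $A\to\mathbb H^0(\cK)$. Multiplication by $y_i$ sends it into the kernel of $H^0(\cK_0(1))\to\mathbb H^0(\cK(1))$. Since $H^f(\cK_{f+1}(1))=0$, this last kernel is the image of $H^0(\cK_1(1))$. This proves (c).
\end{proof}

Let $i$ be the initial degree of $G$, and abbreviate $f_j=f_j(G)$ and $t_j=t_j(G)$. Choose a complement $F_j$ of $WG_{j-1}$ in $G_j$, and for $j\ge i$ put
\[
B^j=\Sym(W\oplus F_i\oplus\dots\oplus F_j).
\]
This ring has two gradings. The \Def{degree} is $1$ on $W$ and $k$ on $F_k$. The \Def{order} is $0$ on $W$ and $1$ on each $F_k$. Elements of order $1$ map to $G$, and the homogeneous ones that map to zero are the \Def{relations}. All relations of degree $j+1$ lie in $B^j$.

Let $\PP_j$ be the variety of pairs $(p,\xi)$ with $0\ne p\in W^*$ and $0\ne\xi\in(F_i\oplus\dots\oplus F_j)^*$, modulo the two scalings given by the gradings. It is a projective bundle over $\PP(W^*)$. Let $T_j\subset\PP_j$ be the common zero set of the relations of degree $j+1$. Evaluation at a point of $T_j$ also kills the relations of degree $j$, so it defines linear forms on $G_j$ and $WG_j$. This gives an injective morphism $T_j\to\Sigma_{j+1}$, whence
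\begin{equation}\label{dimT}
\dim T_j+1\le t_{j+1}.
\end{equation}

Call a bounded complex $K$ of finitely generated bigraded free $B^j$-modules \Def{admissible} if $K_0=B^j$, the basis elements of $K_q$ have orders in $[1,q]$ for $q\ge1$, and the basis elements of $K_1$ map to relations. Its \Def{excess} is the maximum of $\deg b-j\ord b$ over all basis elements $b$. Tensor products of admissible complexes are admissible, and their lengths and excesses add.

\begin{lemma}\label{tower}
Let $j\ge i$, let $Z\subset\PP_j$ be closed and nonempty, and put $l=\dim Z+1$. Then there is an admissible complex over $B^j$ that is exact at all points representing $Z$, has length at most $l$, and has excess at most $l+\sum_{k>j}(f_k+t_k)$.
\end{lemma}

\begin{proof}
We use downward induction on $j$. Put $t=\dim(Z\cap T_j)+1$, so $t\le t_{j+1}$. Choose $l-t$ general relations of degree $j+1$. Their common zero set $Z'$ in $Z$ has dimension $t-1$. Their Koszul complex $L$ is admissible, is exact along $Z\setminus Z'$, and has length and excess $l-t$. If $t=0$, then $Z'$ is empty and $L$ suffices. This case includes all large $j$, so it starts the induction.

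Let $t>0$ and $f=f_{j+1}$. The set
\[
Z^+=\{(p,y_0\xi,y)\ |\ (p,\xi)\in Z',\ 0\ne(y_0,y)\in\CC\oplus F_{j+1}^*\}\subset\PP_{j+1}
\]
is the image of a $\PP^f$-bundle over $Z'$. It is closed of dimension $t+f-1$. Let $K$ be the complex over $B^{j+1}$ that induction provides for $Z^+$.

Let $y_1,\dots,y_f$ be a basis of $F_{j+1}$, and let $y_0$ be a new variable of degree and order $0$. Substitute $e\mapsto y_0e$ for all $e\in F_i\oplus\dots\oplus F_j$. This turns $K$ into a complex over $B^j[y_0,\dots,y_f]$ in which the $y$-degree of a basis element is its order. Lemma \ref{elimination} yields a complex $K'$ over $B^j$ of length at most $t$ that is exact along $Z'$.

A basis element $b'=b\,y_0^{-\beta_0}\cdots y_f^{-\beta_f}$ of $K'_q$ has order $\beta_0$, and $1\le\beta_0\le\ord b-f\le q$. Moreover,
\[
\deg b'-j\ord b'=\deg b-(j+1)\ord b+\beta_0 .
\]
So the excess of $K'$ exceeds that of $K$ by at most $t$. The image of a basis element of $K'_1$ has order $1$. By Lemma \ref{elimination}(c), with $y_0$ then set equal to $1$, it lies in the ideal of $B^{j+1}$ generated by the relations. Hence it is a relation, and $K'$ is admissible.

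The complex $L\otimes K'$ is exact along $Z$ and has length at most $l$. Its excess is at most
\[
(l-t)+t+(t+f)+\sum_{k>j+1}(f_k+t_k)\le l+\sum_{k>j}(f_k+t_k).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{modulebound}]
Let $i$ be the largest integer such that $G_\gamma$ is not contained in the submodule generated by the elements of degree less than $i$. Dividing by this submodule preserves $f_j$ for $j\ge i$ and does not increase any $t_j$. So we may assume that $i$ is the initial degree of $G$ and that $S_{\gamma-i}G_i\ne0$.

Apply Lemma \ref{tower} to $Z=\PP_i$, for which $l=n+f_i-1$. Then apply Lemma \ref{elimination} with $A=S$, taking a basis of $F_i$ as the variables $y$. We get a complex $K'$ of graded free $S$-modules that is exact away from the origin. Its basis elements have degree at most
\[
e=n+f_i-1+\sum_{j>i}(f_j+t_j).
\]
By Lemma \ref{elimination}(c), $H_0(K')=S/J$ for an ideal $J$ that annihilates $G_i$. Since $K'$ has homology of finite length, the local cohomology spectral sequence shows that $H_0(K')$ is a subquotient of $H^n_{S_+}(K'_n)$. This module vanishes in degrees greater than $e-n$. Hence $\gamma-i\le e-n$.
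\end{proof}

\section{Very ample polytopes with gaps of largest possible degree}\label{Gaps}

We return to the notation of Section \ref{Background} and put
\[
\Delta=\max\big(0,\ \min(c,\ d+1-c)\big).
\]
Thus $\Delta=0$ when $c>d$, that is, when $N\ge2d+2$.

\begin{theorem}\label{main}
Let $\cA$ be a very ample configuration with gaps, and let $\alpha=\alpha(\cA)$. Put $b=\min(s,d-1)$ if $\cA$ is polytopal, and $b=s$ otherwise. Then
\[
\gamma(\cA)\le V-2-\alpha(c-1)+(b-\alpha)\Delta .
\]
In particular, a very ample $d$-polytope $\cP$ with gaps satisfies
\[
\gamma(\cP)\le V-2c+(d-3)\Delta,
\]
and so $\gamma(\cP)\le V-2N+2d+2$ if $N\ge2d+2$ or $d=3$.
\end{theorem}

Before the proof we show that the last bound cannot be improved for any $d\ge3$ and $N\ge2d+2$.

\begin{example}[\emph{Extremal segmental fibrations}]\label{sharp}
Let $d\ge3$, $l\ge1$, and $m\ge4$. Let $\cQ\subset\RR^{d-1}$ have the $d+1$ vertices $0$, $\ve_1,\dots,\ve_{d-1}$, and $\ve_1+\ve_2$. It is an iterated pyramid over a unit square. Let $\cP\subset\RR^d$ be the convex hull of the segments
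\[
\{0\}\times[0,l],\qquad \{\ve_1+\ve_2\}\times[m,m+1],\qquad \{\ve_k\}\times[0,1]\quad(1\le k\le d-1).
\]
For $d=3$ and $l=1$ this is the polytope $\cP_m$ of \cite{BDGM}. A lattice segmental fibration with fibers of positive length, over a polytope all of whose triangulations are unimodular, is very ample \cite[Theorem 3]{LM}. So $\cP$ is very ample, with $N=2d+1+l$ and $c=d+l$.

The polytope $\cP$ is the union of three pieces. One is the simplex spanned by the lower ends of the segments, which has volume $m$. The other two lie over the simplices of $\cQ$ that contain the diagonal $[0,\ve_1+\ve_2]$, and each has volume $l+d-1$. Hence $V-2c=m-2$.

The point $(m-3)\ve_1+\ve_2$ is a sum of $m-2$ vertices of $\cQ$ in exactly two ways. The corresponding sums of lattice points of $\cP$ have last coordinate at most $m-2$ in one case and at least $m$ in the other. So the value $m-1$ gives a gap of degree $m-2$, and Theorem \ref{main} forces $\gamma(\cP)=V-2c$.

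The coefficient of $\alpha$ is also the right one. The polytopes $\cP_{k,a}$ of Laso\'n and Micha{\l}ek have $c=d+1=2k$ and, by the same dissection, $V=a+k(2k-1)$. For $a\ge k+2$ they have $\alpha=k$ and $\gamma=a-2$ \cite[Theorem 12]{LM}. This is equality in the first bound of Theorem \ref{main}.
\end{example}

For the rest of this section $\cA$ is very ample and has gaps. We apply Section \ref{Modules} to $G=\CC[\overline M]/\CC[M]$, where $W$ has basis $\cA$. The gaps form a basis of $G$, and $f_j(G)=f_j$. Our aim is to compare $t_j=t_j(G)$ with $h_j^*-f_j$. Fix $j\ge2$, and let $r(\vv)$ be the number of $\vv$-rigid gaps of degree $j$.

\begin{lemma}\label{rigidcount}
\begin{enumerate}[{\rm (a)}]
\item $r(\vv)\le h_j^*-f_j$ for all $\vv\in\cA$.
\item If $\vv\ne\vv'$ and $r(\vv),r(\vv')>0$, then at least one of $r(\vv)$ and $r(\vv')$ is at most $h_j^*-f_j-(c-1)$.
\end{enumerate}
\end{lemma}

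\begin{proof}
We may assume $r(\vv)>0$. By Lemma \ref{delete}, $\cA_\vv$ spans $\RR^{d+1}$ and all gaps lie in $C_\vv$. The minimal gaps and the $\vv$-rigid gaps of degree $j$ are therefore counted by $\sum_gf_j(\cA_\vv,g)$. By (F2),
\begin{equation}\label{surplus}
h_j^*-f_j-r(\vv)\ge\sum_g\big(h_j(\cA_\vv,g)-f_j(\cA_\vv,g)\big).
\end{equation}
This proves (a).

Suppose that (b) fails. Then every summand in \eqref{surplus}, for $\vv$ and for $\vv'$, is less than $c-1=c(\cA_\vv)$. Let $\vx$ be a $\vv$-rigid gap of degree $j$ and put $g=\vx+\ZZ\cA_\vv$. Since $f_j(\cA_\vv,g)>0$, Lemma \ref{growth} shows that $C_\vv\cap g$ has no point of degree less than $j$. In particular $\ZZ\cA_\vv\ne\ZZ^{d+1}$. Likewise $\ZZ\cA_{\vv'}\ne\ZZ^{d+1}$.

We claim that $\cB=\cA\setminus\{\vv,\vv'\}$ spans $\RR^{d+1}$. If not, it spans the kernel of a primitive integral linear form $\ell$ with $\ell(\vv)>0$ and $\ell(\vv')\ne0$. If $\ell(\vv')<0$, then $\ell$ vanishes on $C_\vv\cap C_{\vv'}$. This is impossible, as that cone contains the gaps $\vx$ and $\vx-\vv$. If $\ell(\vv')>0$, then $\ell$ defines a facet of $C$, and all but finitely many points of $\overline M$ with $\ell\in\{0,1\}$ lie in $M$. It follows that $\cB$ generates $\ZZ^{d+1}\cap\ker\ell$ and that $\ell(\vv)=1$ or $\ell(\vv')=1$. Then $\cA_{\vv'}$ or $\cA_\vv$ generates $\ZZ^{d+1}$, a contradiction. The claim follows.

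Write $g=k\vv+\ZZ\cA_\vv$ with $k\in\ZZ$, and put $g'=k\vv+\ZZ\cB$. Since $g'\subset g$, the set $\RR_{\ge0}\cB\cap g'$ has no point of degree less than $j$. Also $g'\subset\ZZ\cA_{\vv'}$. Applying (F2) in the lattice $\ZZ\cA_{\vv'}$, we get
\[
\sum_{i\ge j}h_i(\cA_{\vv'},\ZZ\cA_{\vv'})\ge\sum_{i\ge j}h_i(\cB,g')=\deg X_\cB\ge c-1 .
\]
By Lemma \ref{growth}, the trivial coset contributes at least $c-1$ to \eqref{surplus} for $\vv'$. This is a contradiction.
\end{proof}

Assume now that $\Sigma_j\ne\emptyset$. Let $\cZ$ be an irreducible component of dimension $t_j-1$, let $Y\subset\PP(W^*)=\PP^{N-1}$ be its image, and put $\delta=\dim Y$. We regard $p$ as a function on $\cA$ and $\xi$ as a function on the gaps of degree $j-1$. Let $I$ and $J'$ be the supports of $p$ and $\xi$ at a general point of $\cZ$, and put $J=J'+I$. Definition \ref{sigma} shows that $J$ consists of gaps and that
\begin{equation}\label{closed}
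\vx\in J,\quad \va\in\cA,\quad \vx-\va\in C\qquad\Longrightarrow\qquad \va\in I\ \text{ and }\ \vx-\va\in J'.
\end{equation}

The torus $(\CC^*)^{d+1}$ acts on $\cZ$ and on $Y$. Its fixed points in $\PP^{N-1}$ are the coordinate points, which we identify with the elements of $\cA$. Taking limits under a general one-parameter subgroup shows that $Y$ contains a fixed point, and at least two if $\delta\ge1$. If $(\vv,\xi)\in\cZ$ and $\xi(\vx)\ne0$, then $\vx+\vv$ is a $\vv$-rigid element of $J$. Let $\kappa(\vv)$ be the number of $\vv$-rigid elements of $J$. Every nonempty fiber of $\cZ\to Y$ has dimension at least $t_j-1-\delta$, so
\begin{equation}\label{fiber}
1\le\kappa(\vv)\le r(\vv)\quad\text{ and }\quad t_j\le\kappa(\vv)+\delta\qquad\text{for all }\vv\in Y\cap\cA .
\end{equation}
Together with Lemma \ref{rigidcount}, this gives our first estimate:
\begin{equation}\label{first}
t_j\le h_j^*-f_j+\max(0,\ \delta+1-c).
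\end{equation}
The second estimate deals with large $\delta$.

\begin{lemma}\label{second}
If $\delta>d$, then $t_j\le h_j^*-f_j+d+1-c$.
\end{lemma}

\begin{proof}
Take general $\theta_1,\dots,\theta_d\in W$. The subset of $\cZ$ on which $p(\theta_1)=\dots=p(\theta_d)=0$ has a component $\cZ_1$ whose image in $Y$ has positive dimension, and $\dim\cZ_1\ge t_j-1-d$. For general $\theta_0\in W$, the equation $p(\theta_0)=0$ defines a nonempty proper subset $\cZ_0\subset\cZ_1$ with $\dim\cZ_0\ge t_j-2-d$.

Consider the filtration \eqref{filtration} for $E=\CC[\overline M]$. For $(p,\xi)\in\cZ_1$, the form $\eta$ of Definition \ref{sigma} lifts to a nonzero form on $WE_{j-1}$. This lift vanishes on $\CC[M]_j$ and on $(\theta_1,\dots,\theta_d)E_{j-1}$, so it descends to $WU_{j-1}$. Let $K'\subsetneq WU_{j-1}$ be the common kernel of these forms, and put $K=K'\cap U_{j-1}$. Then $1\in K$, because $\theta_0^j\in\CC[M]$.

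Let $m\in E_{j-1}$ represent an element of $K$. Then $p(\theta_0)\xi(m)=0$ on $\cZ_1$. As $\cZ_1$ is irreducible, $\xi(m)=0$ on $\cZ_1$. Hence $WK\subset K'$. Since $K'\ne\CC^\Gamma$, Lemma \ref{product} gives $\dim K'/K\ge c$.

The forms $\eta$ that come from $\cZ_0$ vanish on $K'+U_{j-1}$. They fill a cone of dimension at least $t_j-1-d$, because $\eta$ determines $(p,\xi)$. Therefore
\begin{align*}
h_j^*-f_j&=\dim WU_{j-1}/U_{j-1}\\
&=\dim K'/K+\dim WU_{j-1}/(K'+U_{j-1})\ge c+t_j-1-d .\qedhere
\end{align*}
\end{proof}

The third estimate is needed only when $2c\le d$. It counts $h^*_j$ by a shifted triangulation, as in \cite{BS}. Fix $\vv_0\in Y\cap\cA$. Choose generic weights $w:\cA\to\RR$ with $w(\vv_0)$ so large that the associated regular triangulation restricts to a triangulation of $\conv(\cA_{\vv_0})$. Choose a small generic vector $\varepsilon$ in the interior of $C_{\vv_0}$. Then, for $\vx\in\ZZ^{d+1}$, the point $\vx+\varepsilon$ lies on no hyperplane spanned by elements of $\cA$, and it lies in $C$ exactly when $\vx$ does.

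For $\vx\in\overline M$, there is a unique representation $\vx+\varepsilon=\sum_\va\lambda_\va\va$ with $\lambda\ge0$ that minimizes $\sum_\va\lambda_\va w(\va)$. We denote it by $\lambda(\vx)$ and the minimum by $\varphi(\vx)$. Its support $\sigma(\vx)$ is a maximal simplex of the triangulation, and no other representation is supported on a simplex of the triangulation. Call $\vx$ a \Def{box point} if all coordinates of $\lambda(\vx)$ are less than $1$. The monoid $\overline M$ is the disjoint union of the sets $\vx+\ZZ_{\ge0}\sigma(\vx)$ over the box points $\vx$. So there are exactly $h_j^*$ box points of degree $j$. They include the minimal gaps and, by Lemma \ref{delete}(b), the $\vv_0$-rigid gaps.

\begin{lemma}\label{escape}
Let $\ell$ be a linear form whose maximum on $\cA$ is attained only at $\vv$, and let $\vx$ be a $\vv$-rigid gap of degree $j$. Then there is a box point $\vz$ of degree $j$, not a minimal gap, with $\ell(\vz)\ge\ell(\vx)$.
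\end{lemma}

\begin{proof}
We may assume that $\vx$ is not a box point. By rigidity, $\lambda(\vx)_\vv\ge1$ and all other coordinates of $\lambda(\vx)$ are less than $1$. Consider the pairs $(\vy,u)$, where $\vy\in\overline M$ has degree $j-1$, $0\ne u\in\ZZ_{\ge0}^{\cA_\vv}$, and
\[
\vy+\sum_\va u_\va(\va-\vv)=\vx-\vv .
\]
Such pairs exist by Lemma \ref{delete}(a), applied to the gap $\vx-\vv$. Applying $\ell$ shows that there are finitely many. Choose one that minimizes
\[
\varphi(\vy)+\sum_\va u_\va\big(w(\va)-w(\vv)\big).
\]

Put $t=\sum u_\va$. Then $\lambda(\vy)+u$ represents $\vx+(t-1)\vv+\varepsilon$. It is not the optimal representation, since that one differs from $\lambda(\vx)$ only in the coordinate $\vv$. Hence there is an $\va\notin\sigma(\vy)$ with $u_\va>0$. The point $\vz=\vy+\va$ satisfies $\varphi(\vz)<\varphi(\vy)+w(\va)$ and $\ell(\vz)\ge\ell(\vx)$, and it is not a minimal gap.

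Suppose that $\lambda(\vz)_\vb\ge1$ for some $\vb$. Then $\vy'=\vz-\vb\in\overline M$ and $\varphi(\vy')=\varphi(\vz)-w(\vb)$. Obtain $u'$ from $u$ by lowering $u_\va$ by one and, if $\vb\ne\vv$, raising $u_\vb$ by one. If $u'=0$, then $\vx=\vy+\va$, contrary to rigidity. So $(\vy',u')$ is one of our pairs and has smaller cost, a contradiction. Thus $\vz$ is a box point.
\end{proof}

\begin{lemma}\label{third}
$t_j\le h_j^*-f_j+c$.
\end{lemma}

\begin{proof}
Let $\cD$ be the set of box points of degree $j$ that are neither minimal gaps nor $\vv_0$-rigid elements of $J$. Then $h^*_j-f_j=\kappa(\vv_0)+\#\cD$. We claim that
\[
\cD\cup(\cA\setminus I)\cup\{\vv_0\}\quad\text{spans }\RR^{d+1}.
\]
This gives $\#\cD\ge\#I-1-c\ge\delta-c$, and the lemma then follows from \eqref{fiber}.

Suppose that a linear form $\ell\ne0$ vanishes on this set. We may assume $\max_\cA\ell>0$. Let $\ell'$ be a generic form close to $\ell$. It has a unique maximizer $\vv$ on $\cA$, and $\vv\in I\setminus\{\vv_0\}$. Let $\vx$ maximize $\ell'$ on $J$. By \eqref{closed}, $\vx$ is $\vv$-rigid, so Lemma \ref{escape} gives a box point $\vz$, not a minimal gap, with $\ell'(\vz)\ge\max_J\ell'$. If $\vz$ were a $\vv_0$-rigid element of $J$, then $\vz-\vv_0+\vv\in J$ would have a larger value of $\ell'$. Hence $\vz\in\cD$.

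Letting $\ell'$ tend to $\ell$, we obtain $0\ge\max_{J}\ell=\max_{J'}\ell+\max_\cA\ell$. So $\ell$ is negative on $J'$. Since $J'\subset C$, the form $\ell$ takes a negative value on $\cA$. The same argument then applies to $-\ell$ and shows that $\ell$ is positive on $J'$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{first} and Lemmas \ref{second} and \ref{third},
\begin{equation}\label{degreewise}
f_j+t_j\le h_j^*+\Delta\qquad\text{for all } j\ge2 .
\end{equation}
We show that $\Delta$ can be dropped when $j>b$. This is clear if $\Sigma_j$ is empty. Otherwise there is a rigid gap of degree $j$ by \eqref{fiber}, so $j\le s$ by Lemma \ref{rigidcount}(a). It remains to treat the case where $\cA$ is polytopal and $j\ge d$.

If $\delta\ge c$, then $Y$ meets $X_\cA$. The intersection contains a fixed point of the torus, which is a vertex $\vv$ of $\conv(\cA)$. Then $\cA_\vv$ is the set of all lattice points of $\conv(\cA_\vv)$, and a $\vv$-rigid gap of degree $j$ lies in $C_\vv$. This contradicts (F3). So $\delta<c$, and \eqref{first} gives $f_j+t_j\le h_j^*$.

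Now let $i$ be as in Theorem \ref{modulebound}. Since $f_i>0$, we have $\alpha\le i\le b$. By \eqref{hopf}, $f_i\le h_i^*-c$ and $h_j^*\ge c$ for $1\le j<i$. Therefore
\begin{align*}
\gamma(\cA)&\le i-1-c+\sum_{j\ge i}h_j^*+(b-i)\Delta\\
&\le i-1-c+\big(V-1-(i-1)c\big)+(b-i)\Delta\\
&=V-2-i(c-1)+(b-i)\Delta .
\end{align*}
As $c\ge1$, the right-hand side does not decrease when $i$ is replaced by $\alpha$. For polytopes, use $\alpha\ge2$ and $b\le d-1$.
\end{proof}

\section{Few lattice points and the Eisenbud--Goto inequality}\label{Few}

There are only finitely many smooth $d$-polytopes with a given number of lattice points \cite{Bogart}. Example \ref{sharp} shows that this fails for very ample polytopes when $d\ge3$ and $N\ge2d+2$. It holds for all smaller $N$.

\begin{theorem}\label{finite}
For each $d$ there are, up to affine lattice automorphisms, only finitely many very ample configurations $\cA\subset\ZZ^d$ with at most $2d+1$ points.
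\end{theorem}

The reason is that, in small codimension, every gap is close to $M$.

\begin{lemma}\label{trace}
Let $\cA$ be very ample and let $\vx$ be a gap of degree $k$. Then there are $\vv\in\cA$ and an integer $t\ge1$ with $\vx+t\vv\in M$ and
\[
d\le(c-1)\Big(1+\frac kt\Big).
\]
\end{lemma}

\begin{proof}
For each $\vv\in\cA$, write $\vx+t_\vv\vv=\sum_\va u_{\va\vv}\va$ with $u_{\vv\vv}=0$, as in Lemma \ref{delete}(a). Put $t=\min t_\vv$. The nonnegative $N\times N$ matrix $U=(u_{\va\vv}/t_\vv)$ has trace $0$ and column sums $1+k/t_\vv$. By the Perron--Frobenius theorem, its spectral radius $\rho$ is an eigenvalue and $1<\rho\le1+k/t$.

The map $\RR^\cA\to\RR^{d+1}$ sends every column of $U-\mathrm{Id}$ to a multiple of $\vx$. So $U-\mathrm{Id}$ has rank at most $c+1$, and $1$ is an eigenvalue of $U$ of multiplicity at least $d$. The other $c$ eigenvalues have real part at least $-\rho$. Hence $0\ge d+\rho-c\rho$.
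\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
We have $c\le d$, so $t\le(d-1)k$ in Lemma \ref{trace}. Thus every point of $\overline M$ of degree $d$ has the form $\vy-t\vv$, where $\vv\in\cA$, $t\ge0$, and $\vy\in M$ has degree at most $d^2$. It follows that
\[
V\le\sum_jh_j^*\binom{2d-j}{d}=\#\{\vx\in\overline M\ |\ \deg\vx=d\}\le N\binom{N+d^2}{N}.
\]
There are only finitely many lattice $d$-polytopes of bounded volume, up to equivalence \cite{LZ}.
\end{proof}

\begin{corollary}\label{EG}
Let $X=X_\cA\subset\PP^{N-1}$ be a normal projective toric variety. Then
\[
\reg X\le2\deg X-\codim X .
\]
The Eisenbud--Goto inequality $\reg X\le\deg X-\codim X+1$ holds in each of the following cases:
\begin{enumerate}[{\rm (a)}]
\item $\codim X>\dim X$;
\item $\cA$ is polytopal and $\codim X=\dim X$;
\item $\cA$ is polytopal and $\dim X\le4$;
\item $\cA$ is polytopal and $X$ is smooth.
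\end{enumerate}
In particular, it holds with at most finitely many exceptions in each dimension.
\end{corollary}

\begin{proof}
By \eqref{regformula} and the inequality $s\le V-c$, we may assume that there are gaps and need only bound $\gamma$. From \eqref{hopf} we get $V\ge2+(s-1)c$. So the term $(b-\alpha)\Delta$ in Theorem \ref{main} is at most $V-2$, and $\gamma\le2V-c-3$. This proves the first assertion.

By Theorem \ref{main}, inequality \eqref{EGgaps} holds whenever
\[
(b-\alpha)\Delta\le(\alpha-1)(c-1).
\]
In case (a) we have $\Delta=0$. In case (b) we have $\Delta=1$ and $b-\alpha\le d-3<c-1$.

In case (c) the left-hand side vanishes unless $d=4$ and $\alpha=2$, and then $b-\alpha\le1$. Lemma \ref{trace} gives $4\le3(c-1)$ in this situation. So $c\ge3$ and $\Delta\le2\le c-1$.

For (d), by (a) and (b) it is enough to show that a smooth polytope $\cP$ with $d\ge3$ and $N\le2d$ has no gaps. By the lower bound theorem \cite{Barnette}, a simple polytope with at most $2d$ vertices has at most $d+2$ facets. So it is a simplex or, combinatorially, a prism over a simplex. A smooth simplex is a dilated unimodular simplex, which has no gaps.

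In the prism case all lattice points of $\cP$ are vertices. By smoothness, one simplex facet is unimodular and the other lies at lattice distance one from it. The two facets have parallel edges, all of lattice length one. So $\cP$ is the product of a unimodular simplex and a unit segment, and again there are no gaps.

The last assertion follows from (a) and Theorem \ref{finite}.
\end{proof}

The only loss in small codimension is the term $\Delta$ in \eqref{degreewise}. We have not been able to remove it, and we know no example in which it is needed.

\begin{conjecture}\label{conj}
For every very ample configuration, $f_j+t_j\le h_j^*$ for all $j$.
\end{conjecture}

By the proof of Theorem \ref{main}, this would give $\gamma\le V-2-\alpha(c-1)$ without restriction, and hence the Eisenbud--Goto inequality for all normal projective toric varieties.

\end{document}
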